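\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Random extrapolation for tall matrix games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds an $\eps$-saddle point of a matrix game with $n$ rows and $d$ columns in expected time $\Ot(nd+d\sqrt n/\eps)$. It covers zero-sum games and hard-margin classification. For $n\ge d$, the best previous first-order bounds were $\Ot(nd+n\sqrt d/\eps)$ and $\Ot(nd+n(d/\eps)^{2/3}+d/\eps^2)$, and the new bound improves both. In particular, accuracy $1/\sqrt n$ is reached in nearly linear time. The method keeps a crude table of dual weights and removes its bias by random extrapolation along one sampled row. A dyadic averaging rule makes the path so stable that only $\Ot(n)$ corrections are needed to keep the table within a factor of two, and a sketch locates them without scanning the rows.
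\end{abstract}

\section{Introduction}
We study the matrix game
\begin{equation}\label{eq:game}
\min_{x\in\X}\ \max_{y\in\mathbb S_n}\ \ip{y}{Ax},
\end{equation}
where $A\in\mathbb R^{n\times d}$, $\mathbb S_n$ is the probability simplex, and $\X$ is either the simplex $\mathbb S_d$ or the Euclidean unit ball. The first choice gives two-player zero-sum games. The second gives maximum-margin linear classification with $n$ examples and $d$ features. Our focus is the tall case $n\ge d$. Throughout, $\Ot$ hides factors polylogarithmic in $nd/\eps$.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Method & Running time & At $\eps=n^{-1/2}$\\
\midrule
Mirror-prox \cite{Nem04} & $nd/\eps$ & $n^{3/2}d$\\
Sampling \cite{GK95,CHW12} & $n/\eps^2$ & $n^2$\\
Variance reduction \cite{CJST19} & $nd+n\sqrt d/\eps$ & $n^{3/2}d^{1/2}$\\
Ball acceleration \cite{CJJS21} (ball only) & $nd/\eps^{2/3}+d\sqrt n/\eps$ & $n^{4/3}d$\\
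Ball acceleration with sketching \cite{CJJS24} & $nd+n(d/\eps)^{2/3}+d/\eps^2$ & $n^{4/3}d^{2/3}$\\
Interior point \cite{BLL21} (simplex only) & $nd+d^{5/2}$ & $nd+d^{5/2}$\\
\midrule
Theorem~\ref{th:main} & $nd+d\sqrt n/\eps$ & $nd$\\
\bottomrule
\end{tabular}
\caption{Time to solve \eqref{eq:game} to accuracy $\eps$ for dense $A$ with $n\ge d$, without logarithmic factors.}
\label{tab}
\end{table}

Stochastic methods for \eqref{eq:game} sample rows according to their current dual weights. A step along one row costs $O(d)$, but it changes all $n$ weights, and following these changes is the bottleneck. Carmon, Jambulapati, Jin and Sidford \cite{CJJS24} lowered this cost to $n(d/\eps)^{2/3}$. They single out the accuracy $\eps=1/\sqrt n$, the statistical scale for $n$ examples, where their method takes time $n^{4/3}d^{2/3}$. They also leave open whether their approach can be combined with variance reduction.

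Two questions have therefore remained open. Can tall games be solved to accuracy $1/\sqrt n$ in nearly linear time? More generally, can the larger dimension in the bound $nd+\sqrt{nd\max\{n,d\}}/\eps$ of \cite{CJST19} be replaced by the smaller one?

\textbf{Contributions.} We answer both questions positively, and we return the strategies of both players. The starting point is the random extrapolation of Alacaoglu, Fercoq and Cevher \cite{AFC20}. In their method the full dual update is only virtual. A few of its coordinates are computed, and the realized change is rescaled so that the step is correct in expectation. For \eqref{eq:game}, this means that weights known within a factor of two are sufficient.

The new ingredient is a way to maintain such weights in total time $\Ot(nd)$ beyond the cost of the steps. We average the iterates so that the convergence proof bounds the movement of the weights at every dyadic time scale at once. The same bound pays for the variance of the extrapolation.

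\section{Preliminaries}
\subsection{Notation}
The rows of $A$ are $a_1,\dots,a_n$, and $N=\nnz(A)+n+d$. Coordinates of dual vectors are superscripts. We count operations on real numbers, including $\exp$, $\log$, square roots and uniform sampling.

\begin{assumption}\label{as}
One of the following holds.\\
$\triangleright$ $\X=\mathbb S_d$, the norm is $\|\cdot\|_1$, and $\|a_j\|_\infty\le1$ for all $j$.\\
$\triangleright$ $\X$ is the Euclidean unit ball, the norm is $\|\cdot\|_2$, and $\|a_j\|_2\le 1$ for all $j$.
\end{assumption}

We append a level variable to $x$ and work with $u=(x,\theta)\in\U=\X\times[-1,1]$ and $\|u\|^2=\|x\|^2+\theta^2$. Let $C$ be the matrix with rows $c_j=(a_j,-1)$. Then
\[
|\ip{c_j}{u}|\le2\quad\text{on }\U,\qquad \|C^\top y\|_*^2\le2\|y\|_1^2\quad\text{for all }y\in\mathbb R^n.
\]
Let $V(u',u)$ be $\frac12(\theta'-\theta)^2$ plus the relative entropy of $x'$ from $x$ for the simplex, or plus $\frac12\|x'-x\|_2^2$ for the ball. Let $z_0$ be the center of $\U$. We have $V(u',u)\ge\frac12\|u'-u\|^2$ and $V(u,z_0)\le\Omega:=1+\log d$. The map $P_z(g)=\arg\min_{u\in\U}\ip gu+V(u,z)$ takes $O(d)$ time, and $z^+=P_z(g)$ satisfies
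\begin{equation}\label{eq:prox}
\ip{g}{z^+-u}\le V(u,z)-V(u,z^+)-V(z^+,z)\qquad\forall u\in\U.
\end{equation}

\subsection{Optimality}
Put $f(x)=\max_j\ip{a_j}{x}$ and $\underline f(y)=\min_{x\in\X}\ip y{Ax}$, and let $f_\star$ be the value of the game. A pair $(x,y)\in\X\times\mathbb S_n$ is an \emph{$\eps$-saddle point} if $f(x)-\underline f(y)\le\eps$. This can be checked in time $O(N)$.

For $y\in\mathbb R^n$, let $\Lag(u,y)=\theta+\ip y{Cu}$. Its gradient in $u$ is $g(y)=(0,1)+C^\top y$. If $y\ge0$ is nonzero and $y'=y/\|y\|_1$, then
\begin{equation}\label{eq:normalize}
\min_{u\in\U}\Lag(u,y)\le\underline f(y').
\end{equation}
To see this, take $x$ to be a best response to $y'$ and $\theta=\underline f(y')$.

\subsection{Smoothing}
The method runs in phases. A phase starts from a point with error at most $\Delta\le2$ and halves the error. Set $\Lambda=2\log(100n/\Delta)$ and $\tau=\Delta/(8\Lambda)$. We use a convex $C^2$ penalty that is exponential on the right and logarithmic on the left:
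\[
\phi(r)=\frac1n\begin{cases}e^r,&r\ge0,\\ 1-\log(1-r),&r\le0.\end{cases}
\]
With $r_j(u)=\ip{c_j}{u}/\tau$, define
\[
F(u)=\theta+\tau\sum_{j=1}^n\phi(r_j(u)),\qquad y^j(u)=\phi'(r_j(u))>0,\qquad G(u)=F(u)-f_\star+\frac\Delta8 .
\]
Thus $\nabla F(u)=g(y(u))$. We write $D(u',u)=F(u')-F(u)-\ip{\nabla F(u)}{u'-u}$. Finally, let $s(r)=1+\max\{0,-r\}$. This is the distance over which $\phi'$ changes by a constant factor near $r$.

\begin{lemma}\label{lem:smooth}
Let $u=(x,\theta)$ and $u'$ belong to $\U$, and put $y=y(u)$, $y'=y(u')$.
\begin{enumerate}
\item[(a)] $F(x,f(x))\le f(x)+\tau$ and $F(u)\ge f(x)+\tau-\Delta/8$.
\item[(b)] $\|y\|_1\le e\,G(u)/\tau$. In particular, $G(u)>0$.
\item[(c)] $F(u)+\ip{\nabla F(u)}{u'-u}\le\Lag(u',y)+\tau$.
\item[(d)] $\displaystyle \frac{D(u',u)}{\tau}\ge\max\Big\{\sum_j\big(\sqrt{y^j}-\sqrt{y'^j}\big)^2,\ \frac1{3n}\sum_j\min\big\{1,\log^2(y^j/y'^j)\big\}\Big\}$.
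\end{enumerate}
\end{lemma}
The second bound in (d) is the purpose of the logarithmic branch. It charges a relative change in the weight of any row, however light, and it fails for the usual softmax.

\section{Algorithm}
We first describe random extrapolation \cite{CERS18,AFC20} in the form that we need. Let $\bar y_t=y(u_t)$ be the exact weights at the current point. They are too expensive to compute, so we store a table $p$ of older values. If a row $j$ is drawn with probability $q^j$, then
\begin{equation}\label{eq:re}
p+\frac{\bar y_t^j-p^j}{q^j}\,\mathbf e_j
\end{equation}
is an unbiased estimate of $\bar y_t$ that reads a single row. Here $\mathbf e_j$ is a coordinate vector.

Take $q=p/\|p\|_1$. If $p$ is within a factor of two of $\bar y_t$, the variance of \eqref{eq:re} is controlled by the first sum in Lemma~\ref{lem:smooth}(d). We must therefore find the rows whose entries are about to become inaccurate. A sketch can do this in time proportional to $d$ times the second sum in Lemma~\ref{lem:smooth}(d), without its factor $1/n$.

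Checking only consecutive iterates would miss slow drift. We therefore compare $u_t$ with $u_{t-2^l}$ whenever $2^l$ divides $t$, and we need the sum of $D(u_{t-2^l},u_t)$ over all these pairs to be small. To obtain this, we choose $u_t$ so that the proximal iterate $z_t$ is an extrapolation of $u_t$ along exactly these differences:
\begin{equation}\label{eq:dyadic}
z_t=u_t+B\sum_{l\in I(t)}(u_t-u_{t-2^l}),\qquad I(t)=\{l\in\{0,\dots,K-1\}:\ 2^l\text{ divides }t\}.
\end{equation}
Pairing \eqref{eq:dyadic} with $\nabla F(u_t)$ produces the required divergences, together with function values that telescope on each level $l$.

We also refresh the rows cyclically, so that no entry gets too old. Split them greedily into blocks $\mathcal R_0,\dots,\mathcal R_{m-1}$, each with $O(d)$ nonzeros of $C$. After adding empty blocks, $m=O(N/d)$ is a power of two. The parameters are
\begin{equation}\label{eq:par}
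\begin{gathered}
K=1+\log_2m,\qquad \delta=\frac1{4K},\qquad W=1800K\Lambda,\\
B=\sqrt{\frac{528\,\Omega Wm}{\tau\Delta}},\qquad \eta=\frac{2\Omega}{KB\Delta},\qquad T=\lceil240KB\rceil .
\end{gathered}
\end{equation}
In particular, $T=\Ot(\sqrt{N/d}/\Delta)$ and $B\tau\ge4$.

\begin{algorithm}[h]
\caption{Random extrapolation with dyadic averaging (one phase)}\label{alg}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $\Delta\le2$ and $x_0\in\X$ with $f(x_0)-f_\star\le\Delta$.
\STATE $u_0=(x_0,f(x_0))$, \ $\hat y_0=y(u_0)$, \ $v_0=0$, \ $s_0^j=s(r_j(u_0))$ for all $j$
\FOR{$t=1,\dots,T$}
\STATE $z_t=P_{z_{t-1}}\big(\eta\,g(\hat y_{t-1}+v_{t-1})\big)$
\STATE $u_t=\big(z_t+B\sum_{l\in I(t)}u_{t-2^l}\big)\big/\big(1+B|I(t)|\big)$
\STATE $J_t=\mathcal R_{t\bmod m}\cup\{j:\ |r_j(u_t)-r_j(u_{t-2^l})|>\delta s_{t-1}^j\text{ for some }l\in I(t)\}$
\STATE $p_t^j=y^j(u_t)$ for $j\in J_t$, and $p_t^j=\hat y_{t-1}^j$ otherwise
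\STATE Draw $j_t$ from the distribution $q_t=p_t/\|p_t\|_1$
\STATE $\hat y_t^{j_t}=y^{j_t}(u_t)$, and $\hat y_t^j=p_t^j$ for $j\ne j_t$
\STATE $v_t=(p_t-\hat y_{t-1})+(\hat y_t-p_t)/q_t^{j_t}$
\STATE $s_t^j=s(r_j(u_t))$ for $j\in J_t\cup\{j_t\}$, and $s_t^j=s_{t-1}^j$ otherwise
\ENDFOR
\end{algorithmic}
\end{algorithm}

We say that row $j$ is \emph{refreshed} at time $t$ if $t=0$ or $j\in J_t\cup\{j_t\}$. Only refreshed coordinates are written. In the extrapolation $v_t$, each realized change is divided by the probability of making it.

Let $\E_t$ denote expectation given $j_1,\dots,j_{t-1}$. These draws determine $z_t$, $u_t$, $J_t$ and $p_t$, and
\begin{equation}\label{eq:unbiased}
\E_t[\hat y_{t-1}+v_t]=\bar y_t:=y(u_t).
\end{equation}

\section{Convergence analysis}
Until Section~\ref{sec:time}, the sets $J_t$ are assumed to be computed exactly. All proofs are in Appendix~\ref{app}. We begin with a single iteration.

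\begin{lemma}\label{lem:one}
Define $\ell_t(u)=F(u_t)+\ip{\nabla F(u_t)}{u-u_t}$ and
\[
\Phi_t(u)=\frac{V(u,z_t)}{\eta}-\ip{C^\top v_t}{z_t-u},\qquad \xi_t=C^\top(\bar y_t-\hat y_{t-1}-v_t).
\]
For all $t\ge1$ and $u\in\U$,
\begin{multline*}
F(u_t)-\ell_t(u)+B\sum_{l\in I(t)}\big[F(u_t)-F(u_{t-2^l})+D(u_{t-2^l},u_t)\big]\\
\le\Phi_{t-1}(u)-\Phi_t(u)+\frac\eta2\|C^\top v_{t-1}\|_*^2+\ip{\xi_t}{z_t-u}.
\end{multline*}
\end{lemma}
When this inequality is summed, its left side accumulates the \emph{dyadic variation}
\[
\D_k=\sum_{t=1}^k\sum_{l\in I(t)}D(u_{t-2^l},u_t).
\]

\subsection{Accuracy of the table}
Both the staleness of the table and the cost of line 6 are bounded by $\D_k$. We measure them by
\[
H_t=\sum_j\Big(\sqrt{\bar y_t^j}-\sqrt{\hat y_{t-1}^j}\Big)^2,\qquad
w_{t,l}^j=\frac{r_j(u_t)-r_j(u_{t-2^l})}{s_{t-1}^j}.
\]

\begin{lemma}\label{lem:table}
The following hold for every outcome of the draws.
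\begin{enumerate}
\item[(a)] Both $p_t$ and $\hat y_t$ lie between $\bar y_t/2$ and $2\bar y_t$ coordinatewise, and $s(r_j(u_t))\le\frac32s_t^j$ for all $j$.
\item[(b)] $\sum_{t\le k}H_t\le2Km\,\D_k/\tau$ for all $k\le T$.
\item[(c)] $\sum_{t\le T}\sum_{l\in I(t)}\sum_j\min\{1,(w_{t,l}^j)^2\}\le750Kn\,\D_T/\tau$.
\end{enumerate}
\end{lemma}

\subsection{Progress and stability}
Write $u_t=(x_t,\theta_t)$, $x^{av}=\frac1T\sum_{t=1}^Tx_t$ and $y^{av}=\frac1T\sum_{t=1}^T\bar y_t$.

\begin{theorem}\label{th:phase}
Let Assumption~\ref{as} hold and choose the parameters by \eqref{eq:par}. With probability at least $9/10$, Algorithm~\ref{alg} satisfies
\[
f(x^{av})\le\min_{u\in\U}\Lag(u,y^{av})+\frac\Delta4,\qquad \D_T\le60K\Delta,\qquad \max_{t\le T}\|\bar y_t\|_1\le W.
\]
\end{theorem}
Since $\Delta/\tau=8\Lambda$, the sum in Lemma~\ref{lem:table}(c) is then $\Ot(n)$. On average, a row is flagged by the test in line 6 only polylogarithmically many times, although the phase has $\Ot(\sqrt{N/d}/\Delta)$ iterations.

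The vector $y^{av}$ is never formed, so we estimate it after the phase from the stored iterates. For each row $j$, cut $\{1,\dots,T\}$ into runs, starting a new run whenever $j$ is refreshed. The table entry has a constant value $\hat y^j$ on a run. Cut the run further into pieces of length $\lceil1/\hat y^j\rceil$, the last of which may be shorter. Independently for every piece $Q$, draw a uniform time $t_Q\in Q$, and set
\begin{equation}\label{eq:breve}
\breve y^j=\frac1T\sum_{\text{pieces }Q\text{ of row }j}|Q|\;y^j(u_{t_Q})>0.
\end{equation}

\begin{lemma}\label{lem:dual}
Fix an outcome of Algorithm~\ref{alg} for which the conclusions of Theorem~\ref{th:phase} hold. With probability at least $59/60$ over the times $t_Q$, the pair $(x^{av},\breve y/\|\breve y\|_1)$ is a $\Delta/2$-saddle point.
\end{lemma}

\subsection{Running time}\label{sec:time}
We implement line 6 with a binary tree over the rows, whose nodes store random signed sums of rescaled rows. We run phases with $\Delta=2,1,\frac12,\dots$ while $\Delta>\eps$. A phase is repeated until its output passes the saddle point check.

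\begin{theorem}\label{th:main}
Let Assumption~\ref{as} hold and let $\eps\in(0,1)$. There is a randomized algorithm that always returns an $\eps$-saddle point of \eqref{eq:game} and has expected running time
\[
\Ot\Big(nd+\frac{\sqrt{Nd}}{\eps}\Big)\ \le\ \Ot\Big(nd+\frac{d\sqrt n}{\eps}\Big).
\]
When $\X=\mathbb S_d$, the expected time is $\Ot\big(nd+\sqrt{N\min\{n,d\}}/\eps\big)$.
\end{theorem}

\begin{remark}
We compare with Table~\ref{tab} for dense $A$ and $n\ge d$.\\
$\triangleright$ The accuracy-dependent term of \cite{CJST19} is reduced by the factor $\sqrt{n/d}$.\\
$\triangleright$ Since $2\sqrt n/\eps\le n+\eps^{-2}$, our bound is at most $\Ot(nd+d/\eps^2)$. This removes the term $n(d/\eps)^{2/3}$ from \cite{CJJS24} for every $\eps$.\\
$\triangleright$ For $n=d^{5/4}$ and $\eps=d^{-3/4}$, our bound is $d^{19/8}$. All other entries of the table, including the interior point method, are at least $d^{5/2}$.\\
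$\triangleright$ Given $n$ labeled points in the unit ball with margin $\gamma$, we find a separator with margin $\gamma/2$ in time $\Ot(nd+d\sqrt n/\gamma)$. This is nearly linear for $\gamma\ge1/\sqrt n$.
\end{remark}

\begin{remark}
There is no gain for square matrices. The term $nd$ remains for sparse inputs, because sums of rows are dense. We do not claim that $d\sqrt n/\eps$ is optimal, and it is open whether $d^{3/2}/\eps$ is attainable. We have not optimized logarithmic factors, analyzed bit complexity, or run experiments.
\end{remark}

\section{Related works}
The sampling methods of \cite{GK95,CHW12} take time $\Ot((n+d)/\eps^2)$, which is sublinear at low accuracy. Variance reduction gives $\Ot(N+\sqrt{N(n+d)}/\eps)$ \cite{CJST19}, with refinements when rows and columns are both sparse \cite{CJST20}.

The closest work is \cite{CJJS24}. It tracks every entry of $Ax$ to additive accuracy $\Ot(\eps)$ with a multiscale data structure, and it pays at least $n$ for each update of this estimate. We track entries only relative to their slack, and we touch a row only when it has moved or is sampled or scheduled. The method of \cite{CJJS24} returns the primal strategy. A general reduction that recovers dual strategies is given in \cite{CJOS25}.

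Karmarkar, O'Carroll and Sidford \cite{KOS26a} solve \eqref{eq:game} with $\Ot(\eps^{-2/3})$ matrix-vector products; see \cite{KOS26b} for the classification problem. On a dense matrix these products alone cost $nd/\eps^{2/3}$, which is at least our bound whenever $\eps\ge n^{-3/2}$.

Extrapolating along a sampled coordinate goes back to the stochastic primal-dual method of \cite{CERS18}. The method of \cite{AFC20} combines it with dual updates restricted to the rows that a step touches, and this combination is the model for lines 7--10. There, the touched rows are given by the sparsity pattern. Here, they are found from the movement of the iterate. The estimator \eqref{eq:re} is also a form of SAGA \cite{DBL14}, and line 4 is a forward-reflected step \cite{MT20}. The auxiliary sequence in Lemma~\ref{lem:ghost} is due to \cite{NJLS09} and is also used in \cite{AFC20}.

With the single level $l=0$, rule \eqref{eq:dyadic} is an anytime online-to-batch conversion \cite{Cut19}. Using its Bregman terms to absorb variance follows \cite{JRGS20,All17}. Pairing a gradient with several lagged differences is the idea behind Zames--Falb multipliers \cite{ZF68}. Adding a small logarithmic barrier to entropy for stability appears in the bandit literature \cite{BCL18}.

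Detecting large relative changes on dyadic time intervals with sketches is a technique from interior point methods \cite{BLSS20,BLL21,DLY21}. Those methods obtain the needed stability from short Newton steps. To our knowledge, obtaining it for a first-order method through \eqref{eq:dyadic} is new.

\appendix
\section{Proofs}\label{app}
\subsection{Proof for the smoothing}
Let $\lambda(r)=\log(n\phi'(r))$. It equals $r$ for $r\ge0$ and $-\log(1-r)$ for $r\le0$. Checking the two branches gives
\begin{equation}\label{eq:lam}
\lambda'=\frac1s\le1,\qquad \log s=\max\{0,-\lambda\},\qquad \phi''\le\min\{\phi',\,n(\phi')^2\}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
(a) If $\theta=f(x)$, then $r_j\le0$ and $\phi(r_j)\le1/n$ for all $j$. This gives the first claim.

We prove the second claim for all $\theta\le2$. In this range $r_j\ge-3/\tau$, so $\phi(r_j)\ge-\frac1n\log(1+3/\tau)$. For a row attaining $f(x)$, we instead use the tangent of $\phi$ at $\log n$, which gives $\phi(r)\ge r-\log n$. Hence
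\[
F(x,\theta)\ge f(x)-\tau\log\big(n(1+3/\tau)\big).
\]
Since $\Delta\le2$ and $1\le\Lambda\le e^{\Lambda/2}=100n/\Delta$, we have $en(1+3/\tau)\le26en\Lambda/\Delta\le e^\Lambda$. Therefore $F(x,\theta)\ge f(x)-\tau(\Lambda-1)=f(x)+\tau-\Delta/8$.

(b) By convexity and $\lambda'\le1$, we have $\phi(r)-\phi(r-1)\ge\phi'(r-1)\ge\phi'(r)/e$. Thus
\[
F(u)-F(x,\theta+\tau)\ge-\tau+\tau\|y\|_1/e.
\]
As $\theta+\tau\le2$, the proof of (a) gives $F(x,\theta+\tau)\ge f_\star+\tau-\Delta/8$. Adding the two inequalities gives (b).

(c) With $r_j=r_j(u)$, the left side equals $\Lag(u',y)+\tau\sum_j[\phi(r_j)-r_j\phi'(r_j)]$. By convexity, each bracket is at most $\phi(0)=1/n$.

(d) The quantity $D(u',u)/\tau$ is a sum of scalar divergences. Fix a row and write $r,r'$ for its two arguments and $\alpha=\phi'(r)$, $\beta=\phi'(r')$. Its divergence is $\int_r^{r'}(\phi'(\rho)-\alpha)\,d\rho$. Substitute $\omega=\phi'(\rho)$ and use the two bounds on $\phi''$ in \eqref{eq:lam}. The divergence is at least each of
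\[
\int_\alpha^\beta\frac{\omega-\alpha}{\omega}\,d\omega=\beta-\alpha-\alpha\log\frac\beta\alpha,
\qquad
\int_\alpha^\beta\frac{\omega-\alpha}{n\omega^2}\,d\omega=\frac{e^\mu-1-\mu}{n},
\]
where $\mu=\log(\alpha/\beta)$. The first is at least $(\sqrt\alpha-\sqrt\beta)^2$, because $\log(\beta/\alpha)\le2(\sqrt{\beta/\alpha}-1)$. For the second, use $e^\mu-1-\mu\ge\frac13\min\{1,\mu^2\}$.
\end{proof}

\subsection{Proof for one iteration}
\begin{proof}[Proof of Lemma~\ref{lem:one}]
Line 5 is equivalent to \eqref{eq:dyadic}, and it makes $u_t$ a convex combination of points of $\U$. For any $u'$ we have
\[
\ip{\nabla F(u_t)}{u_t-u'}=F(u_t)-F(u')+D(u',u_t).
\]
By \eqref{eq:dyadic}, the left side of the lemma therefore equals $\ip{\nabla F(u_t)}{z_t-u}$. Next,
\[
\nabla F(u_t)=g(\hat y_{t-1}+v_{t-1})+C^\top v_t-C^\top v_{t-1}+\xi_t.
\]
Applying \eqref{eq:prox} to line 4 gives
\[
\ip{\nabla F(u_t)}{z_t-u}\le\Phi_{t-1}(u)-\Phi_t(u)-\ip{C^\top v_{t-1}}{z_t-z_{t-1}}-\frac{V(z_t,z_{t-1})}{\eta}+\ip{\xi_t}{z_t-u}.
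\]
By Young's inequality, the third and fourth terms sum to at most $\frac\eta2\|C^\top v_{t-1}\|_*^2$.
\end{proof}

\subsection{Proof for the table}
Call $[t-2^l,t]$ a \emph{dyadic interval} if $l\in I(t)$. An interval with nonnegative integer endpoints and length at most $m=2^{K-1}$ is partitioned by its maximal dyadic subintervals. There are at most two of each length, hence at most $2K$ in total.

\begin{proof}[Proof of Lemma~\ref{lem:table}]
Fix $t\ge1$ and $j$, and let $t_j<t$ be the last time before $t$ at which $j$ was refreshed. The cyclic blocks ensure $t-t_j\le m$. Write $\rho=r_j(u_{t_j})$. Then $\hat y_{t-1}^j=\phi'(\rho)$ and $s_{t-1}^j=s(\rho)$.

(a) Entries refreshed at time $t$ are exact, so it suffices to bound the old entry when $j\notin J_t$. Each dyadic piece of $[t_j,t]$ ends at a time in $(t_j,t]$. At that time, row $j$ was tested on this piece with threshold $\delta s(\rho)$ and was not flagged. Hence
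\[
|r_j(u_t)-\rho|\le2K\delta s(\rho)=s(\rho)/2.
\]
The function $s$ is $1$-Lipschitz, so $s(r_j(u_t))\le\frac32s(\rho)$. Moreover, by \eqref{eq:lam},
\[
|\lambda(r_j(u_t))-\lambda(\rho)|\le\int_0^{s(\rho)/2}\frac{d\omega}{s(\rho)-\omega}=\log2 .
\]

(b) Apply the Cauchy--Schwarz inequality to the dyadic pieces of $[t_j,t]$. Then enlarge the sum to all dyadic intervals in $[t-m,t]$:
\[
\Big(\sqrt{\bar y_t^j}-\sqrt{\hat y_{t-1}^j}\Big)^2\le2K\sum_{\text{dyadic }[a,b]\subseteq[t-m,t]}\Big(\sqrt{\bar y_b^j}-\sqrt{\bar y_a^j}\Big)^2 .
\]
The range of the sum no longer depends on $j$. Summing over $j$ and using Lemma~\ref{lem:smooth}(d), we get $H_t\le\frac{2K}\tau\sum_{[a,b]}D(u_a,u_b)$. A given dyadic interval lies in $[t-m,t]$ for at most $m$ values of $t$, which proves (b).

(c) Put $\mu_l=|\log(\bar y_t^j/\bar y_{t-2^l}^j)|$ for $l\in I(t)$, and note that $0\in I(t)$. We claim that
\begin{equation}\label{eq:w}
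\min\{1,(w_{t,l}^j)^2\}\le125\big(\min\{1,\mu_l^2\}+\min\{1,\mu_0^2\}\big).
\end{equation}
This is clear if $\mu_l>1$ or $\mu_0>1$. Otherwise, \eqref{eq:lam} and part (a) show that on the segment between $r_j(u_{t-2^l})$ and $r_j(u_t)$,
\[
s\le e\,s(r_j(u_t))\le e^2s(r_j(u_{t-1}))\le\tfrac32e^2s_{t-1}^j .
\]
Since $dr=s\,d\lambda$, we obtain $|w_{t,l}^j|\le\frac32e^2\mu_l$, and \eqref{eq:w} follows.

The sum of \eqref{eq:w} over $l\in I(t)$ is at most $250K\sum_{l\in I(t)}\min\{1,\mu_l^2\}$. Now sum over $j$ and $t$, and apply the second bound of Lemma~\ref{lem:smooth}(d).
\end{proof}

\subsection{Proofs for progress and stability}
The next lemma moves an expectation past a maximum.

\begin{lemma}\label{lem:ghost}
Let $(\chi_i)$ be a finite martingale difference sequence, and let $(b_i)$ be a predictable sequence in $\U$. For every $\eta'>0$,
\[
\E\max_{u\in\U}\sum_i\ip{\chi_i}{b_i-u}\le\frac\Omega{\eta'}+\frac{\eta'}2\sum_i\E\|\chi_i\|_*^2 .
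\]
\end{lemma}
\begin{proof}
Set $b_1'=z_0$ and $b_{i+1}'=P_{b_i'}(\eta'\chi_i)$. By \eqref{eq:prox} and Young's inequality,
\[
\sum_i\ip{\chi_i}{b_i'-u}\le\frac\Omega{\eta'}+\frac{\eta'}2\sum_i\|\chi_i\|_*^2\qquad\forall u\in\U .
\]
The points $b_i'$ are predictable, so $\E\ip{\chi_i}{b_i-b_i'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:phase}]
Lemma~\ref{lem:smooth}(a) gives $G(u_0)\le\Delta+\tau+\Delta/8\le2\Delta$. Let $\bar T$ be the first $t\le T$ with $G(u_t)>30K\Delta$, and let $\bar T=T$ if there is none. The event $\{t\le\bar T\}$ is determined by $j_1,\dots,j_{t-1}$.

\emph{Step 1: the weights are bounded.} Let $1\le t\le\bar T$, and let $u'$ be the average of the points $u_{t-2^l}$, $l\in I(t)$. By convexity, $G(u')\le30K\Delta$. Line 5 gives $u_t-u'=(z_t-u')/(1+B|I(t)|)$, so $|r_j(u_t)-r_j(u')|\le4/(B\tau)\le1$ for all $j$. By $\lambda'\le1$ and Lemma~\ref{lem:smooth}(b),
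\[
\|\bar y_t\|_1\le e\|y(u')\|_1\le30e^2K\Delta/\tau=240e^2K\Lambda\le W.
\]
The bound also holds at $t=0$. Lemma~\ref{lem:table}(a) then gives $\|p_t\|_1\le2W$ and $\|\hat y_{t-1}\|_1\le2W$.

\emph{Step 2: second moments.} Let $t\le\bar T$. Split $H_t=H_t'+H_t''$ into the rows inside and outside $J_t$. By Cauchy--Schwarz,
\[
\|p_t-\hat y_{t-1}\|_1^2\le2\big(\|\bar y_t\|_1+\|\hat y_{t-1}\|_1\big)H_t'\le6WH_t' .
\]
For positive $\alpha\le2\beta$ we have
\begin{equation}\label{eq:chi}
(\alpha-\beta)^2/\beta\le(1+\sqrt2)^2(\sqrt\alpha-\sqrt\beta)^2\le6(\sqrt\alpha-\sqrt\beta)^2 .
\end{equation}
Let $\pi_t=\|\hat y_t-p_t\|_1/q_t^{j_t}$ be the size of the sampled part of $v_t$. Then $\E_t\pi_t=\|\bar y_t-p_t\|_1$, and \eqref{eq:chi} gives
\[
\E_t\pi_t^2=\|p_t\|_1\sum_j\frac{(\bar y_t^j-p_t^j)^2}{p_t^j}\le12WH_t'' .
\]
Consequently,
\[
\E_t\|v_t\|_1^2\le\Big(\sqrt{6WH_t'}+\sqrt{12WH_t''}\Big)^2\le18WH_t .
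\]
Also $\|\bar y_t-\hat y_{t-1}-v_t\|_1\le\E_t\pi_t+\pi_t$, and the second moment of this bound is at most $4\E_t\pi_t^2\le48WH_t$. Since $\|C^\top y\|_*^2\le2\|y\|_1^2$,
\begin{equation}\label{eq:var}
\E_t\big[\|C^\top v_t\|_*^2+\|\xi_t\|_*^2\big]\le132WH_t .
\end{equation}

\emph{Step 3: summation.} Sum Lemma~\ref{lem:one} over $t\le\bar T$. On level $l$, the function values telescope to $G(u_k)-G(u_0)$, where $k$ is the largest multiple of $2^l$ not exceeding $\bar T$. We keep $G(u_{\bar T})$ from level $0$ and use $G>0$ on the other levels. Moreover, $\Phi_0(u)\le\Omega/\eta$ and $-\Phi_{\bar T}(u)\le\frac\eta2\|C^\top v_{\bar T}\|_*^2$. Thus, for all $u\in\U$,
\[
\sum_{t\le\bar T}\big(F(u_t)-\ell_t(u)\big)+BG(u_{\bar T})+B\D_{\bar T}
\le2KB\Delta+\frac\Omega\eta+\sum_{t\le\bar T}\Big(\frac\eta2\|C^\top v_t\|_*^2+\ip{\xi_t}{z_t-u}\Big).
\]
Take the maximum over $u$ and then the expectation. By \eqref{eq:unbiased}, Lemma~\ref{lem:ghost} applies with $\chi_t=\mathbf 1_{\{t\le\bar T\}}\xi_t$, $b_t=z_t$ and $\eta'=\eta$. Together with \eqref{eq:var} and Lemma~\ref{lem:table}(b), it bounds the right side by
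\[
2KB\Delta+\frac{2\Omega}\eta+\frac{132\,\eta WKm}{\tau}\,\E\D_{\bar T}=3KB\Delta+\frac B2\,\E\D_{\bar T},
\]
where the equality uses \eqref{eq:par}. Hence $\E\Psi\le3KB\Delta$ for
\[
\Psi=\max_{u\in\U}\sum_{t\le\bar T}\big(F(u_t)-\ell_t(u)\big)+BG(u_{\bar T})+\frac B2\D_{\bar T}.
\]

\emph{Step 4: conclusion.} All three terms of $\Psi$ are nonnegative. For the first, take $u$ to be a minimizer of $F$ on $\U$. By Markov's inequality, $\Psi\le30KB\Delta$ with probability at least $9/10$.

On this event $G(u_{\bar T})\le30K\Delta$, which forces $\bar T=T$. We get $\D_T\le60K\Delta$, and Step 1 bounds the weights. Since $T\ge240KB$, Lemma~\ref{lem:smooth}(c) gives
\[
\frac1T\sum_{t=1}^TF(u_t)\le\frac\Delta8+\min_{u\in\U}\frac1T\sum_{t=1}^T\ell_t(u)\le\frac\Delta8+\tau+\min_{u\in\U}\Lag(u,y^{av}).
\]
By Lemma~\ref{lem:smooth}(a) and convexity, the left side is at least $f(x^{av})+\tau-\Delta/8$.
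\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
For a piece $Q$ of row $j$, put $c_Q=c_j$ and $\zeta_Q=\sum_{t\in Q}\bar y_t^j-|Q|\bar y_{t_Q}^j$. The variables $\zeta_Q$ are independent and have mean zero. If $|Q|=1$, then $\zeta_Q=0$. Otherwise the table entry on $Q$ satisfies $\hat y^j<1$, so $|Q|\le2/\hat y^j$. In both cases,
\[
\E\zeta_Q^2\le2\sum_{t\in Q}\frac{(\bar y_t^j-\hat y_t^j)^2}{\hat y_t^j}.
\]
Each $\hat y_t^j$ equals $\bar y_t^j$ or $\hat y_{t-1}^j$. Therefore \eqref{eq:chi} and Lemma~\ref{lem:table}(a,b) give
\[
\sum_Q\E\zeta_Q^2\le12\sum_{t\le T}H_t\le S:=\frac{1440K^2m\Delta}{\tau}.
\]
Let $Z=T\max_{u\in\U}[\Lag(u,y^{av})-\Lag(u,\breve y)]=\max_{u\in\U}\sum_Q\zeta_Q\ip{c_Q}u$. Then
\[
\max\{Z,0\}\le\max_{u\in\U}\sum_Q\ip{-\zeta_Qc_Q}{z_0-u}+\Big|\sum_Q\zeta_Q\ip{c_Q}{z_0}\Big|.
\]
By Lemma~\ref{lem:ghost} with $\eta'=\sqrt{\Omega/S}$, the first term has expectation at most $2\sqrt{\Omega S}$. The second has expectation at most $\sqrt S$, because $|\ip{c_Q}{z_0}|\le1$. By \eqref{eq:par}, $\Omega S\le3K^2B^2\Delta^2/W$. Hence
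\[
\E\max\{Z,0\}\le3\sqrt{\Omega S}\le KB\Delta\le T\Delta/240 .
\]
So $Z\le T\Delta/4$ with probability at least $59/60$. In that case, Theorem~\ref{th:phase} and \eqref{eq:normalize} give $f(x^{av})\le\underline f(\breve y/\|\breve y\|_1)+\Delta/2$.
\end{proof}

\subsection{Proof for the running time}
We use the following form of the Johnson--Lindenstrauss lemma \cite{Ach03}. Let $\gamma_1,\dots,\gamma_n$ be independent and uniform in $\{\pm\kappa^{-1/2}\}^\kappa$. For every fixed $w\in\mathbb R^n$, with probability at least $1-2e^{-\kappa/24}$,
\begin{equation}\label{eq:jl}
\tfrac12\|w\|_2^2\le\Big\|\sum_jw^j\gamma_j\Big\|_2^2\le\tfrac32\|w\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first implement one phase.

\emph{The sketch.} Take $\kappa=\lceil24\log(80nT)\rceil$ and a balanced binary tree whose leaves are the rows. We identify a node $\nu$ with the set of rows below it. The node stores the $\kappa\times(d+1)$ matrix
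\[
M_\nu=\sum_{j\in\nu}\frac{\gamma_jc_j^\top}{\tau s^j},
\]
where $s^j$ is the current value from line 11. Building the tree takes $\Ot(nd)$ time. Changing one $s^j$ takes $\Ot(\nnz(c_j))$ time.

At time $t$, before any refresh, we make one query for each $l\in I(t)$. The query starts at the root, and a visited node \emph{passes} if
\[
\|M_\nu(u_t-u_{t-2^l})\|_2^2\ge\delta^2/2 .
\]
We visit both children of every passing internal node. At a passing leaf $j$, we compute $w_{t,l}^j$ exactly and report $j$ if $|w_{t,l}^j|>\delta$. Each visit costs $\Ot(d)$.

Note that $M_\nu(u_t-u_{t-2^l})=\sum_{j\in\nu}w_{t,l}^j\gamma_j$. Suppose that \eqref{eq:jl} holds for the restriction of $w_{t,l}$ to every node. Then all nodes containing a row with $|w_{t,l}^j|>\delta$ pass, so exactly these rows are reported. Also, a passing node has $\sum_{j\in\nu}(w_{t,l}^j)^2\ge\delta^2/3$, and hence $\sum_{j\in\nu}\min\{1,3(w_{t,l}^j/\delta)^2\}\ge1$. Nodes of equal depth are disjoint, so the query visits
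\begin{equation}\label{eq:visits}
O\Big(1+\delta^{-2}\log(2n)\sum_j\min\{1,(w_{t,l}^j)^2\}\Big)
\end{equation}
nodes.

\emph{Adaptivity.} Consider the ideal run, which uses the exact sets $J_t$ and the same random numbers for drawing $j_t$. Its vectors $w_{t,l}$ are independent of $\gamma_1,\dots,\gamma_n$. It makes at most $2T$ queries, and the tree has fewer than $2n$ nodes. By a union bound, all the required instances of \eqref{eq:jl} hold with probability at least $1-8nTe^{-\kappa/24}\ge9/10$. On this event, induction on $t$ shows that the implemented run coincides with the ideal one.

\emph{Cost of a phase.} Suppose that this event and the conclusions of Theorem~\ref{th:phase} hold. By Lemma~\ref{lem:table}(c), the sum of \eqref{eq:visits} over all queries is $\Ot(T+n)$. This also bounds the number of reported rows.

We maintain $C^\top\hat y_t$, and we keep partial sums of the table in a binary tree for sampling. Refreshing row $j$ and adding its contribution to $C^\top v_t$ then takes $\Ot(\nnz(c_j))$ time. Thus the cyclic block and the sampled row cost $\Ot(d)$ per iteration, as do lines 4 and 5.

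It remains to compute \eqref{eq:breve}. A piece of row $j$ costs $O(\nnz(c_j))$. We charge the last piece of each run to the refresh that set the table entry of that run. Every other piece $Q$ satisfies $\sum_{t\in Q}\hat y_t^j\ge1$, so there are at most $\sum_t\|\hat y_t\|_1\le2WT$ of them. Altogether, the phase takes time
\begin{equation}\label{eq:cost}
\Ot\big(d(n+T)\big)=\Ot\big(nd+\sqrt{Nd}/\Delta\big).
\end{equation}

\emph{All phases.} We abort an attempt if it exceeds the bound \eqref{eq:cost}. Otherwise, we check in time $O(N)$ whether its output is a $\Delta/2$-saddle point. By Theorem~\ref{th:phase} and Lemma~\ref{lem:dual}, an attempt succeeds with probability at least $\frac9{10}\cdot\frac{59}{60}-\frac1{10}>\frac12$. A phase therefore needs at most two attempts in expectation.

Any $x_0\in\X$ is a valid input for $\Delta=2$. The verified output of a phase is a valid input for the next one, since $\underline f\le f_\star$. Summing \eqref{eq:cost} over $\Delta=2,1,\frac12,\dots$ with $\Delta>\eps$ gives the first bound, and $N=O(nd)$ gives the second. If $\X=\mathbb S_d$ and $d>n$, we apply the algorithm to $-A^\top$, which exchanges the two players.
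\end{proof}

\end{document}
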